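\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\vth}{\vartheta}
\newcommand{\mC}{\mathbb C}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mR}{\mathbb R}
\newcommand{\mP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\gm}{\mathfrak m}
\newcommand{\p}{\partial}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pf}[1]{\vskip1mm\noindent\underline{\em #1}:\ }
\begin{document}

\begin{center}
{\LARGE Transfer matrix and complete spectrum\\[2mm]
of the Inozemtsev spin chain\\[3mm]
from the associative Yang-Baxter equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We solve the spectral problem of the elliptic Inozemtsev spin chain of any length $n$ with any spin space $\mC^N$, and of its anisotropic extension built from Felder's dynamical $R$-matrix. We give an explicit commuting transfer matrix with two spectral parameters. It is a sum over permutations of products of Kronecker functions. Its eigenvalues are ratios of Wronskians of Lam\'e functions, labelled by the solutions of $n-1$ multilinear equations. These Bethe equations are complete and have no spurious solutions. For the Hermitian Inozemtsev chain every solution is real and determines a partition of $n$, and the solutions whose partition has at most $N$ rows are in bijection with the ${\rm gl}_N$ multiplets of the chain. The proof starts from the associative Yang-Baxter equation for the exchange terms of Felder's $R$-matrix on states with distinct colours. The other states are reached by letting the dynamical parameters collide.
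\end{abstract}

{\small\tableofcontents}

\section{Introduction and summary}

Throughout, $\Lambda=\mZ+\tau\mZ$ and $\phi$ is the Kronecker function. The elliptic functions are collected in the Appendix.

\subsection{Brief review}

\noindent{\bf Associative Yang-Baxter equation.} The quadratic relation \cite{FK,Aguiar,Pol}
\begin{equation}\label{aybe}
R^\hbar_{12}R^\eta_{23}=R^\eta_{13}R^{\hbar-\eta}_{12}+R^{\eta-\hbar}_{23}R^\hbar_{13}
\end{equation}
is a matrix form of the Fay identity, and it holds for the Baxter-Belavin $R$-matrix. Sechin and Zotov \cite{SZ} extended it to the semi-dynamical $R$-matrix of Arutyunov, Chekhov and Frolov. They found no such equation for Felder's $R$-matrix \cite{Felder}
\begin{equation}\label{felder}
R^{\rm F}_{12}(\hbar,z|\,u)=\sum_{i\ne j}\Big(E_{ii}\otimes E_{jj}\,\phi(\hbar,u_{ij})+E_{ij}\otimes E_{ji}\,\phi(z,-u_{ij})\Big)+\phi(\hbar,z)\sum_iE_{ii}\otimes E_{ii}\,,
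\end{equation}
where $u_{ij}=u_i-u_j$. We call the indices $i=1,\dots,N$ colours. In the rational case the failure of (\ref{aybe}) is computed in \cite{SZ}, and it involves only states with a repeated colour.

\vskip2mm
\noindent{\bf Long-range spin chains.} One application of (\ref{aybe}) is the construction of spin chains with Hamiltonian $\sum_{a<b}\p_zR_{ab}^\hbar(x_a-x_b)|_{\hbar=0}$ and sites
$$
x_a=a/n\,,\qquad a=1,\dots,n\,,\quad n\ge2\,.
$$
The Baxter-Belavin case is treated in \cite{SZ2,CM}. For (\ref{felder}) the same recipe gives
\begin{equation}\label{ham}
H=\sum_{a<b}P_{ab}\,\phi'(\hat u_a-\hat u_b,\,x_a-x_b)\,,\qquad \phi'(u,x)=\p_x\phi(u,x)\,.
\end{equation}
Here $H$ acts on $(\mC^N)^{\otimes n}$, $P_{ab}$ exchanges two sites, and $\hat u_a$ is ${\rm diag}(u_1,\dots,u_N)$ at site $a$. The operator $H$ is Hermitian when $\tau$ and all $u_i$ are imaginary. For $N=2$ a chain of this form appears in \cite{KL2}.

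\vskip2mm
\noindent{\bf The Inozemtsev chain.} At $u=0$, up to a sign and a multiple of the Casimir operator $\sum P_{ab}$, the Hamiltonian (\ref{ham}) becomes
\begin{equation}\label{ino}
H^{\rm I}=\sum_{a<b}\wp(x_a-x_b)\,P_{ab}\,.
\end{equation}
This chain was introduced in 1990 \cite{Ino90}. It interpolates between the Heisenberg and Haldane-Shastry chains. Inozemtsev found operators commuting with it \cite{Ino96}, and Chalykh \cite{Ch24} constructed commuting higher Hamiltonians from elliptic Dunkl operators. For $N=2$ there is a coordinate Bethe ansatz based on the elliptic Calogero-Sutherland model \cite{Ino95,KL1}, whose completeness has been studied for two magnons \cite{KL1}. To our knowledge two problems have remained open: to find a transfer matrix in closed form, and to describe the whole spectrum, with a proof of completeness, even for $N=2$.

\vskip2mm
\noindent{\bf Wronskians and many-body systems.} We use three known ideas. Mukhin, Tarasov and Varchenko \cite{MTV1,MTV2} identified the spectrum of the rational Gaudin model with a fibre of the Wronski map, and deduced simplicity and reality from cyclicity and self-adjointness. Their generating function in $\mC[S_n]$ is a rational relative of (\ref{Q}) below. The operators $Y_i$ of Section \ref{s2} are classical elliptic Dunkl operators \cite{BFV}, whose link to a Calogero-Moser system in the dynamical parameters comes from \cite{EFMV,Ch19}. Finally, Section \ref{s4} uses Krichever's description \cite{Kr} of the Calogero-Moser Lax matrix by Bloch functions.

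\subsection{Summary}

For $\sigma\in S_n$ let $P_\sigma$ move the spin at site $a$ to site $\sigma(a)$. Define the transfer matrix
\begin{equation}\label{Q}
Q(s,z)=\sum_{\sigma\in S_n}\sgn(\sigma)\,P_\sigma\prod_{a=1}^n\phi\big(s-\hat u_a,\;z+x_{\sigma(a)}-x_a\big)\,.
\end{equation}
As $z\to0$, each fixed point of $\sigma$ contributes a simple pole. Hence
\begin{equation}\label{QT}
\begin{gathered}
Q(s,z)=\big(1-z^2\,T(s)+O(z^3)\big)\prod_a\phi(s-\hat u_a,z)\,,\\
T(s)=\sum_{a<b}P_{ab}\,\phi(s-\hat u_b,x_a-x_b)\,\phi(s-\hat u_a,x_b-x_a)\,.
\end{gathered}
\end{equation}
By (\ref{A5}), $T(s)-H$ is a linear combination of the functions $E_1(s-u_i)$ and $E_1'(s-u_i)$ with matrix coefficients. Thus $H$ is the constant term of $T(s)$. At $u=0$,
\begin{equation}\label{T0}
T(s)=\wp(s)\sum_{a<b}P_{ab}-H^{\rm I}\,.
\end{equation}

\begin{theor}\label{t1}
For all $n$, $N$, $u$ and $\tau$, the operators $Q(s,z)$ commute with each other and with $H$.
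\end{theor}

\noindent{\bf States with distinct colours.} Take $N=n$, and let $V$ be the space of states in which every colour occurs once. It has dimension $n!$. For $u\in\mC^n$ let $G_u$ be the group of permutations of the colours that fix $u$.

This case contains all the others. Consider the weight space of $(\mC^N)^{\otimes n}$ with $\nu_i$ spins of colour $i$. Split colour $i$ into $\nu_i$ new colours, all with parameter $u_i$, and send each basis state to the sum of its refinements. This identifies the weight space with the invariants of $S_{\nu_1}\times\dots\times S_{\nu_N}$ in $V$. The identification respects $P_\sigma$ and $\hat u_a$, and therefore $Q$ and $H$.

Let $U$ be $(-1)^{n-1}$ times the cyclic shift of sites $a\mapsto a-1$. It commutes with $Q$, and $U^n=1$. For $m=0,\dots,n-1$ let $V_m\subset V$ be its eigenspace with eigenvalue $e^{2\pi\imath m/n}$. The shifts act freely on the basis states, so $\dim V_m=(n-1)!$.

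\vskip2mm
\noindent{\bf Bethe equations.} From now on $\tau\in\imath\mR_{>0}$. Let $\wp_n$ be the Weierstrass function of the lattice $\Lambda_n=\frac1n\mZ+\tau\mZ$, and put
\begin{equation}\label{lame}
\Theta(z)=\vth(nz|\,n\tau)\,,\quad k(z)=\frac{\Theta'(z)}{\Theta(z)}\,,\quad
\Phi(s,z)=\frac{\Theta'(0)\Theta(s+z)}{\Theta(s)\Theta(z)}\,,\quad \psi(s,z)=e^{-sk(z)}\Phi(s,z)\,.
\end{equation}
The function $\psi$ is Hermite's solution of the Lam\'e equation $\p_s^2\psi=(2\wp_n(s)+\wp_n(z))\psi$.

The real function $h(t)={\rm Im}\,k(\frac1{2n}+t\tau)+2\pi nt$ has period $1$, with one maximum and one minimum per period (Lemma \ref{l2}). For $l=1,\dots,n-1$ let $(t_l,t_l+l/n)$ be the unique arc of the form $\{h>{\rm const}\}$ that has length $l/n$. Set
$$
z_l^-=\frac1{2n}+t_l\tau\,,\qquad z_l^+=z_l^-+\frac{l\tau}{n}\,.
$$
These points depend only on $n$ and $\tau$. The unknown of the Bethe equations is a point
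$$
c=\big((c_1^-:c_1^+),\dots,(c_{n-1}^-:c_{n-1}^+)\big)\in\cX=(\mC\mP^1)^{n-1}.
$$
It determines the functions
\begin{equation}\label{fl}
f_l(s)=\sum_\pm c_l^\pm\,\psi(s,z_l^\pm)\,,\qquad W(s)=\Wr(f_1,\dots,f_{n-1})\,,
\end{equation}
where $\Wr$ is the Wronskian in $s$. The product $\Theta W$ is entire and has $n$ zeros modulo $\Lambda$ (Lemma \ref{l3}). Put $|u|=\sum_iu_i$ and $s_m=(|u|-m\tau)/n$. The Bethe equations of the sector $V_m$ are:
\begin{equation}\label{bethe}
\text{the zeros of }\Theta(s)W(s)\text{ modulo }\Lambda\text{ are }\ u_1-s_m,\ \dots,\ u_n-s_m\,.
\end{equation}
These are $n-1$ conditions, each linear in every pair $(c_l^-,c_l^+)$. To a solution we attach the function $q_{m,c}$ given by
\begin{equation}\label{q}
q_{m,c}(s+s_m,z)=(-1)^{n-1}e^{2\pi\imath mz+sk(z)}\;\frac{\Wr\big(f_1,\dots,f_{n-1},\psi(\cdot,z)\big)(s)}{W(s)}\,.
\end{equation}
We also need
$$
\dot W=\sum_l\Wr(f_1,\dots,\dot f_l,\dots,f_{n-1})\,,\qquad \dot f_l(s)=\sum_\pm c_l^\pm\,\wp_n(z_l^\pm)\,\psi(s,z_l^\pm)\,.
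$$
For a partition $\lambda$ let $S^\lambda$ be the corresponding irreducible module of the symmetric group, and put
\begin{equation}\label{Z}
Z_\lambda(w)=\sum_{j\ge0}w^j\sum_{i_1<\dots<i_j}\ \prod_{r=1}^j(\lambda_{i_r}+j-r)\,.
\end{equation}
The degree of $Z_\lambda$ is the number of rows of $\lambda$.

\begin{theor}\label{t2}
Let $u\in\mC^n$, with any two entries either equal or incongruent modulo $\Lambda$.

(a) The joint eigenvalues of the operators $Q(s,z)$ on $V_m$ are exactly the functions $q_{m,c}$, where $c$ solves (\ref{bethe}). Different pairs $(m,c)$ give different functions. The dimension of the generalized eigenspace $V_{m,c}$ is the multiplicity of the solution $c$. The eigenvalue of $T(s)$ on it is
\begin{equation}\label{Teig}
\frac12\,\frac{\dot W(s-s_m)}{W(s-s_m)}-\frac12\sum_{a=1}^{n-1}\wp(a/n)\,.
\end{equation}

(b) Let $I=\{i:u_i=p\}$ be nonempty. There is a unique partition $\lambda$ of $|I|$ such that
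\begin{equation}\label{type}
\lim_{\epsilon\to0}\,(\epsilon w)^n\,q_{m,c}(p+\epsilon,\epsilon w)=Z_\lambda(w)\,.
\end{equation}
Under permutations of the colours in $I$, the space $V_{m,c}$ is a multiple of $S^\lambda$.

(c) Let all $u_i$ be imaginary. Then $Q(s,z)$ acts on $V_{m,c}$ as a scalar, $V_{m,c}$ is an irreducible $G_u$-module, and $c\in(\mR\mP^1)^{n-1}$.
\end{theor}

In particular, let $u_1,\dots,u_N$ be imaginary and pairwise incongruent. Then each weight space of the chain (\ref{ham}) has an eigenbasis labelled by the solutions for which every partition in (\ref{type}) has one row. The opposite case $u=0$ is our main result.

\begin{theor}\label{t3}
Let $u=0$. Consider all pairs $(m,c)$ such that $\Theta(s)W(s)$ has a zero of order $n$ at $s=m\tau/n$. Call the partition $\lambda$ of $n$ given by (\ref{type}) with $p=0$ the type of the pair.

All these $c$ are real, and exactly $\dim S^\lambda$ pairs have type $\lambda$. For every $N$ the space $(\mC^N)^{\otimes n}$ is a direct sum of irreducible ${\rm gl}_N$-modules, one for each pair whose type $\lambda$ has at most $N$ rows. This module has highest weight $\lambda$ and is a joint eigenspace of the $Q(s,z)$, with eigenvalue $q_{m,c}$. The Inozemtsev Hamiltonian acts on it by the constant
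\begin{equation}\label{energy}
\mathcal E=\wp(s)\sum_{(i,j)\in\lambda}(j-i)+\frac12\sum_{a=1}^{n-1}\wp(a/n)-\frac12\,\frac{\dot W(s+m\tau/n)}{W(s+m\tau/n)}\,,
\end{equation}
where $s$ is arbitrary. The elements $Q(s,z)$ generate a maximal commutative subalgebra of $\mC[S_n]$.
\end{theor}

For spin $1/2$, the highest weight states with $M$ magnons are therefore the solutions for which the limit (\ref{type}) equals $1+nw+M(n-M+1)w^2$. The equations (\ref{bethe}) differ from those of the coordinate ansatz \cite{Ino95,KL1}, and we make no claim about the completeness of the latter.

Section \ref{s2} contains the operator identities, and Section \ref{s3} the properties of the Wronskians. In Section \ref{s4} we compare the two for generic $u$ and prove Theorem \ref{t1}. Theorems \ref{t2} and \ref{t3} are proved in Section \ref{s5}.

\section{Associative YB equation and identities for the transfer matrix}\label{s2}

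Write the basis states of $V$ as $|X\rangle$, where $X_i\in\frac1n\mZ/\mZ$ is the position of colour $i$. Let $\varepsilon(X',X)$ be the sign of the permutation taking $X$ to $X'$. Then
\begin{equation}\label{kernel}
\langle X'|Q(s,z)|X\rangle=\varepsilon(X',X)\prod_{i=1}^n\phi(s-u_i,\,z+X_i'-X_i)\,.
\end{equation}
The following properties are read off from (\ref{kernel}):
\begin{gather}
\Theta(z)^n\prod_i\vth(s-u_i)\;Q(s,z)\ \text{ is entire in }(s,z)\,,\label{P1}\\
Q(s+1,z)=Q(s,z)\,,\qquad Q(s+\tau,z)=e^{-2\pi\imath nz}Q(s,z)\,,\label{P2}\\
Q(s,z+\tfrac1n)=Q(s,z)\,U\,,\qquad Q(s,z+\tau)=e^{-2\pi\imath(ns-|u|)}Q(s,z)\,,\label{P3}\\
\lim_{z\to0}z^nQ(s,z)=1\,.\label{P4}
\end{gather}

In the rest of this section the $u_i$ are pairwise incongruent. Put $X_{ij}=X_i-X_j$, and let $X^{ij}$ be $X$ with the entries $i$ and $j$ exchanged. The exchange terms of (\ref{felder}) define operators
$$
r_{ij}|X\rangle=-\phi(u_{ij},X_{ij})\,|X^{ij}\rangle\,,\qquad Y_i=\sum_{j\ne i}r_{ij}\,.
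$$
We have $r_{ji}=-r_{ij}$, and operators with disjoint pairs of indices commute. They also satisfy the associative Yang-Baxter equation in the form
\begin{equation}\label{aybe2}
r_{ij}r_{jl}+r_{jl}r_{li}+r_{li}r_{ij}=0\,.
\end{equation}
Indeed, the three terms send $|X\rangle$ to multiples of one state. The total coefficient is
$$
\phi(u_{jl},X_{jl})\phi(u_{ij},X_{il})+\phi(u_{li},X_{li})\phi(u_{jl},X_{ji})+\phi(u_{ij},X_{ij})\phi(u_{li},X_{lj})\,,
$$
and it vanishes by (\ref{A3}). Now $[Y_i,Y_j]=\sum_{l\ne i,j}([r_{ij},r_{jl}]+[r_{jl},r_{li}]+[r_{li},r_{ij}])$. Each summand is the difference of the left sides of (\ref{aybe2}) for $(i,j,l)$ and for $(l,j,i)$. So the $Y_i$ commute with each other. They also commute with $U$.

\begin{lemma}\label{l1}
Let $Q(s,z)=A_i/(s-u_i)+B_i+O(s-u_i)$. Then $B_i+A_iY_i=k(z)A_i$.
\end{lemma}

\pf{Proof} Put $w_j=z+X_j'-X_j$. By (\ref{A2}),
$$
\langle X'|A_i|X\rangle=\varepsilon(X',X)\prod_{j\ne i}\phi(u_{ij},w_j)\,,\qquad
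\frac{\langle X'|B_i|X\rangle}{\langle X'|A_i|X\rangle}=E_1(w_i)+\sum_{j\ne i}\big(E_1(u_{ij}+w_j)-E_1(u_{ij})\big)\,.
$$
Replacing $X$ by $X^{ij}$ changes the sign $\varepsilon$ and turns $w_j$ into $z+X'_j-X_i$. Hence, by (\ref{A4}),
\begin{align*}
\frac{\langle X'|A_i\,r_{ij}|X\rangle}{\langle X'|A_i|X\rangle}
&=\frac{\phi(u_{ij},X_{ij})\,\phi(u_{ij},z+X_j'-X_i)}{\phi(u_{ij},w_j)}\\
&=E_1(u_{ij})+E_1(X_{ij})+E_1(z+X_j'-X_i)-E_1(u_{ij}+w_j)\,.
\end{align*}
Adding these expressions gives
$$
\frac{\langle X'|B_i+A_iY_i|X\rangle}{\langle X'|A_i|X\rangle}=\sum_{j=1}^nE_1(z+X_j'-X_i)+\sum_{j\ne i}E_1(X_{ij})\,.
$$
By (\ref{A6}) the first sum is $k(z)$ and the second is zero. $\blacksquare$

For $y\in\mC^n$ and $z\notin\Lambda_n$, let $\mathcal B(y,z)$ be the space of meromorphic functions $g(s)$ with no poles outside the points $u_i+\Lambda$ that satisfy
\begin{gather}
g(s+1)=e^{-k(z)}g(s)\,,\qquad g(s+\tau)=e^{-2\pi\imath nz-\tau k(z)}g(s)\,,\label{bloch}\\
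g(s)={\rm const}_i\cdot\Big(\frac1{s-u_i}-y_i\Big)+O(s-u_i)\,,\qquad i=1,\dots,n\,.\label{local}
\end{gather}
Lemma \ref{l1} and (\ref{P2}) give the following statement:
\begin{equation}\label{QB}
\text{if }Y_iv=y_iv\text{ for all }i,\text{ then every component of }e^{-sk(z)}Q(s,z)v\text{ lies in }\mathcal B(y,z)\,.
\end{equation}

\section{Lam\'e functions and the Wronski map}\label{s3}

The function $\psi(s,z)$ is $\Lambda_n$-periodic in $z$. Under a shift of $s$ by an element of $\Lambda_n$ it is multiplied by a constant, and its multipliers for $1$ and $\tau$ are those in (\ref{bloch}).

Different points $z$ modulo $\Lambda_n$ give different characters of $\Lambda_n$. Otherwise the ratio of two such functions would be elliptic with a single simple pole. Therefore the functions $\psi(\cdot,z)$ are linearly independent.

\begin{lemma}\label{l2}
The points $z_l^\pm$ are well defined and pairwise distinct modulo $\Lambda_n$. The multipliers (\ref{bloch}) are the same for $z_l^-$ and $z_l^+$. Moreover, $n\sum_lz_l^-\equiv(n-1)/2$ modulo $\Lambda$.
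\end{lemma}

\pf{Proof} The function $k$ is odd, $\frac1n$-periodic and real on the real axis. So it is imaginary on the line ${\rm Re}\,z=\frac1{2n}$, and $h$ is odd. Since $k(z+\tau)=k(z)-2\pi\imath n$, the function $h$ has period $1$.

The derivative $h'=|\tau|k'+2\pi n$ is the restriction of an elliptic function of order two, so it has at most two zeros on $\mR/\mZ$. Thus $h$ has one maximum and one minimum and is strictly monotone between them. As the level rises, the length of the arc $\{h>{\rm level}\}$ decreases strictly and continuously from $1$ to $0$. This proves the first claim.

The equality $h(t_l)=h(t_l+l/n)$ says that $k(z_l^+)=k(z_l^-)-2\pi\imath l$, which gives the second claim. Since $h$ is odd, $t_{n-l}\equiv-t_l$ modulo $1$. Hence $\sum_lt_l$ lies in $\mZ$ for odd $n$ and in $\frac12\mZ$ for even $n$. In both cases $n\sum_lt_l\in\mZ$, which is the last claim. $\blacksquare$

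We will use a standard fact: if $r$ functions have distinct orders $d_1,\dots,d_r$ at a point, then their Wronskian has order
\begin{equation}\label{order}
d_1+\dots+d_r-r(r-1)/2
\end{equation}
there. Let $\mP\cong\mC\mP^{n-1}$ be the space of effective divisors of degree $n$ on $\mC/\Lambda$ with sum zero.

\begin{lemma}\label{l3}
The product of $\Theta(s)$ with any Wronskian of linear combinations of the functions $\psi(\cdot,z)$ is entire. The map $\varpi$ that sends $c$ to the divisor of $\Theta W$ is a finite morphism $\cX\to\mP$ of degree $(n-1)!$.
\end{lemma}

\pf{Proof} At a point $p\in\Lambda_n$ every $\psi(\cdot,z)$ has the form ${\rm const}/(s-p)+O(s-p)$. So an $r$-dimensional space of their linear combinations has a basis with distinct orders in $\{-1,1,2,\dots\}$. By (\ref{order}) its Wronskian has at most a simple pole at $p$. This proves the first claim.

By Lemma \ref{l2} each $f_l$ has the multipliers (\ref{bloch}) of the point $z_l^-$. Hence the multipliers of $W$ do not depend on $c$, and the divisor of $W$ on $\mC/\Lambda$ has degree zero and sum $-n\sum_lz_l^-\equiv-(n-1)/2$. The $n$ zeros of $\Theta$ have sum $(n-1)/2$. Thus $\Theta W$ lies in a fixed space of theta functions whose projectivization is $\mP$.

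The $f_l$ are linearly independent for every $c$, so $W\not\equiv0$. Since $W$ is multilinear in $c$, the map $\varpi$ is a morphism with $\varpi^*\cO(1)=\cO(1,\dots,1)$. This line bundle is ample and has degree $(n-1)!$. $\blacksquare$

Let $D_m(u)\in\mP$ be the divisor formed by the points $u_i-s_m$. The Bethe equations read $\varpi(c)=D_m(u)$, and the multiplicity $\mu_c$ of a solution is the local degree of $\varpi$ at $c$.

Remove from $\mP$ the branch locus of $\varpi$, the images of the sets $\{c_l^\pm=0\}$, the divisors with a multiple point, and the divisors that meet $\Lambda_n$. Remove also the translates of these sets by multiples of $\tau/n$. What remains is a nonempty Zariski open set $\mP^\circ$. We call $u$ {\em generic} if $D_m(u)\in\mP^\circ$. This condition does not depend on $m$.

Introduce the differential operator
$$
\mathcal D_c\,g=\frac{\Wr(f_1,\dots,f_{n-1},g)}{W}=\sum_{j=0}^{n-1}a_j(s)\,\p_s^{\,n-1-j}g\,,\qquad a_0=1\,.
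$$
Its coefficients are $\Lambda$-periodic and its kernel is the span of the $f_l$. Hence
\begin{equation}\label{recover}
c_l^-\,\mathcal D_c\psi(s,z_l^-)+c_l^+\,\mathcal D_c\psi(s,z_l^+)=0\,,
\end{equation}
and the two functions $\mathcal D_c\psi(\cdot,z_l^\pm)$ are not both zero. So $c$ can be recovered from the values $q_{m,c}(s,z_l^\pm)$ at one general point $s$.

\begin{lemma}\label{l4}
Let $c$ solve (\ref{bethe}). Then $q_{m,c}$ satisfies (\ref{P1})--(\ref{P4}) with $U$ replaced by $e^{2\pi\imath m/n}$. If $u$ is generic, there is a vector $y=y(m,c)$ such that $e^{-sk(z)}q_{m,c}(s,z)$ is a nonzero element of $\mathcal B(y,z)$ for every $z\notin\Lambda_n$. Locally, $y$ depends holomorphically on $(u,c)$.
\end{lemma}

\pf{Proof} Rewrite (\ref{q}) as
\begin{equation}\label{qexp}
q_{m,c}(s+s_m,z)=e^{2\pi\imath mz}\sum_{j=0}^{n-1}(-1)^ja_j(s)\,\big(k(z)-\p_s\big)^{n-1-j}\,\Phi(s,z)\,.
\end{equation}
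This gives (\ref{P4}) and shows that the poles in $z$ lie in $\Lambda_n$ and have order at most $n$. Multiply the numerator and the denominator of (\ref{q}) by $\Theta(s)$. Then Lemma \ref{l3} and (\ref{bethe}) give (\ref{P1}). The relations (\ref{P2}) and (\ref{P3}) follow from the periodicity properties of $\psi$ and from $ns_m=|u|-m\tau$.

Let $u$ be generic. All $c_l^\pm$ are nonzero, so no $\psi(\cdot,z)$ lies in the span of the $f_l$. Thus $q_{m,c}(\cdot,z)\not\equiv0$.

Put $r=n-1$, $p=u_i-s_m$ and $t=s-p$. The $f_l$ are holomorphic at $p$, and $W$ has a simple zero there. By (\ref{order}) their span has a basis with orders $0,1,\dots,r-2,r$. Modulo this span, any germ $g$ holomorphic at $p$ equals ${\rm const}\cdot t^{r-1}+O(t^{r+1})$. Again by (\ref{order}), $\mathcal D_c$ maps $O(t^{r+1})$ to $O(t)$, while $\mathcal D_ct^{r-1}$ has a pole of order exactly one. Define $y_i$ by $\mathcal D_ct^{r-1}={\rm const}\cdot(1/t-y_i)+O(t)$. Then $\mathcal D_cg$ has this form for every $g$. Taking $g=\psi(\cdot,z)$ gives (\ref{local}). $\blacksquare$

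By (\ref{P3}) and (\ref{recover}), different pairs $(m,c)$ give different functions $q_{m,c}$.

\section{Generic dynamical parameters}\label{s4}

In this section $u$ is generic. Call $y\in\mC^n$ {\em admissible} if $\mathcal B(y,z)\ne0$ for all $z$ in some nonempty open set. The vectors $y(m,c)$ are admissible by Lemma \ref{l4}. The joint eigenvalues of the $Y_i$ are admissible by (\ref{QB}) and (\ref{P4}).

\begin{lemma}\label{l5}
There are at most $n!$ admissible vectors. If $y$ is admissible, then $\dim\mathcal B(y,z)=1$ for general $z$.
\end{lemma}

\pf{Proof} Let $nz\notin\Lambda$. A function with multipliers (\ref{bloch}) and at most simple poles at the $u_i$ has the form $e^{-sk(z)}\sum_j\gamma_j\phi(s-u_j,nz)$. The conditions (\ref{local}) become
$$
L(nz)\gamma=k(z)\gamma\,,\qquad L_{ij}(\zeta)=\delta_{ij}\big(y_i+E_1(\zeta)\big)+(1-\delta_{ij})\,\phi(u_{ij},\zeta)\,.
$$
Here $L$ is the Calogero-Moser Lax matrix with positions $u$ and momenta $y$.

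For admissible $y$ the determinant of $L(nz)-k(z)$ vanishes identically in $z$. The matrix $L(\zeta+l\tau)$ is conjugate to $L(\zeta)-2\pi\imath l$. Hence $L(nz)$ has the eigenvalues
$$
k(z+l\tau/n)+2\pi\imath l\,,\qquad l=0,\dots,n-1\,.
$$
These functions have different poles, so their values are distinct for general $z$. They are then all the eigenvalues, and each is simple. This proves the second claim.

Fix such a $z$. The traces ${\rm tr}\,L(nz)^j$ for $j=1,\dots,n$ take prescribed values. These are polynomial equations in $y$ with leading forms $\sum_iy_i^j$, and the leading forms have no common nonzero root. By B\'ezout's theorem there are at most $n!$ solutions. $\blacksquare$

\begin{lemma}\label{l6}
The vectors $y(m,c)$ are pairwise distinct. If $0\ne v\in V_m$ and $Y_iv=y_iv$ for all $i$, then $y=y(m,c)$ for a solution $c$ with the same $m$, and $Q(s,z)v=q_{m,c}(s,z)\,v$.
\end{lemma}

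\pf{Proof} We first prove a uniqueness statement. Fix a solution $(m,c)$. Suppose a scalar function $\tilde q$ satisfies (\ref{P1}) and (\ref{P3}) with $U$ replaced by $e^{2\pi\imath\tilde m/n}$, and that $e^{-sk(z)}\tilde q\in\mathcal B(y(m,c),z)$.

By Lemma \ref{l5}, $\tilde q=C(z)\,q_{m,c}$ with $C$ meromorphic. The function $C$ has no poles outside $\Lambda_n$, because $q_{m,c}(\cdot,z)\not\equiv0$ there. It has no poles in $\Lambda_n$, by (\ref{P1}), (\ref{P3}) and (\ref{P4}). Moreover,
$$
C(z+\tau)=C(z)\,,\qquad C(z+\tfrac1n)=e^{2\pi\imath(\tilde m-m)/n}\,C(z)\,.
$$
So $C$ is bounded, hence constant, and it vanishes unless $\tilde m=m$.

Apply this to $\tilde q=q_{\tilde m,\tilde c}$. If $y(\tilde m,\tilde c)=y(m,c)$, then $C=1$ by (\ref{P4}), and the two pairs coincide. By Lemma \ref{l3} there are $n\cdot(n-1)!$ pairs $(m,c)$. By Lemma \ref{l5}, the vectors $y(m,c)$ therefore exhaust the admissible vectors.

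Now let $v$ be as in the statement. Its eigenvalue $y$ is admissible, so $y=y(m',c)$ for some pair. By (\ref{QB}) the uniqueness statement applies to each component of $Q(s,z)v$. Thus $Q(s,z)v=q_{m',c}(s,z)\,v'$ for a constant vector $v'$. By (\ref{P4}), $v'=v\ne0$, and hence $m'=m$. $\blacksquare$

\begin{lemma}\label{l7}
For generic $u$ the space $V_m$ has a basis $v_c$, indexed by the solutions of (\ref{bethe}), such that $Q(s,z)v_c=q_{m,c}(s,z)v_c$.
\end{lemma}

\pf{Proof} We show that every $y(m,c)$ is a joint eigenvalue of the $Y_i$ on $V_m$. A common shift of $s$ and all $u_i$ changes nothing, so we restrict to the hyperplane $|u|=m\tau$, where $s_m=0$.

Let $\cX^\circ=\varpi^{-1}(\mP^\circ)$. It is a connected complex manifold. A point $c\in\cX^\circ$ determines $u$ in the hyperplane by $D_m(u)=\varpi(c)$, up to permutations and shifts $u_i\to u_i+\alpha_i+\beta_i\tau$ with $\alpha,\beta\in\mZ^n$ and $\sum\alpha_i=\sum\beta_i=0$.

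A permutation relabels the $y_i$ and, up to conjugation by a permutation of colours, the $Y_i$. A shift leaves the $y_i$ unchanged and conjugates all $Y_i$ by the operator $|X\rangle\mapsto e^{2\pi\imath\sum\beta_iX_i}|X\rangle$. Both conjugating operators commute with $U$. Therefore the condition
$$
y(m,c)\ \text{ is a joint eigenvalue of }\ Y_1,\dots,Y_n\ \text{ on }V_m
$$
depends only on $c$. It is a rank condition on a matrix that is locally holomorphic in $c$, so it defines a closed analytic subset of $\cX^\circ$.

The commuting operators $Y_i$ always have a joint eigenvector in $V_m$. By Lemma \ref{l6} our subset therefore maps onto $\mP^\circ$. It has full dimension and so equals $\cX^\circ$.

We obtain $(n-1)!$ eigenvectors with distinct eigenvalues $y(m,c)$. They form a basis of $V_m$, and Lemma \ref{l6} gives the action of $Q$. $\blacksquare$

\pf{Proof of Theorem \ref{t1}} For imaginary $\tau$ and generic $u$, the operators $Q(s,z)$ commute on $V$ by Lemma \ref{l7}. They then commute with $T(s)$ and with its constant term $H$. By analytic continuation this holds for all $u$ and $\tau$. Every weight space of $(\mC^N)^{\otimes n}$ embeds in $V$, which gives the general case. $\blacksquare$

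\section{Colliding dynamical parameters and the Inozemtsev chain}\label{s5}

Fix $m$ and a point $u^0$ as in Theorem \ref{t2}. After a common shift we may assume $|u^0|=m\tau$, and we let $u$ vary in this hyperplane. Then $s_m=0$, and (\ref{q}) defines $q_{m,c}$ for every $c\in\cX$. For $s\notin\bigcup_i(u_i^0+\Lambda)$ and $z\notin\Lambda_n$, the value $q_{m,c}(s,z)$ is holomorphic in $c$ near the fibre of $\varpi$ over $D=D_m(u^0)$.

\pf{Proof of Theorem \ref{t2}(a)} Let $u\to u^0$ through generic points. Exactly $\mu_c$ solutions tend to each point $c$ of the fibre. Let $\tilde Q$ be any finite linear combination of the operators $Q(s,z)$, and let $\tilde q_c$ be the same combination of the values $q_{m,c}(s,z)$. By Lemma \ref{l7} and continuity, the characteristic polynomial of $\tilde Q$ on $V_m$ at $u^0$ is $\prod_c(t-\tilde q_c)^{\mu_c}$.

The $Q(s,z)$ commute and the functions $q_{m,c}$ are distinct. So these functions are the joint eigenvalues, and $\dim V_{m,c}=\mu_c$. Formula (\ref{Teig}) is derived in the Appendix. $\blacksquare$

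\pf{Proof of Theorem \ref{t2}(b)} Put $s=p+\epsilon$ and $z=\epsilon w$ in (\ref{kernel}), and multiply each factor by $z$. As $\epsilon\to0$, a factor with $i\notin I$ tends to $\delta_{X_i',X_i}$, and a factor with $i\in I$ tends to $w+\delta_{X_i',X_i}$. Let $\Pi_\sigma$ denote the action of a permutation on the colours. Then
\begin{equation}\label{central}
\lim_{\epsilon\to0}(\epsilon w)^nQ(p+\epsilon,\epsilon w)=\sum_{J\subset I}w^{|J|}\sum_{\sigma\in S_J}\sgn(\sigma)\,\Pi_\sigma\,.
\end{equation}
This is a central element of $\mC[S_I]$. Put $\nu=|I|$. Taking traces shows that the coefficient of $w^j$ acts on $S^\lambda$ by
$$
\nu(\nu-1)\cdots(\nu-j+1)\,\frac{\dim(\lambda/1^j)}{\dim S^\lambda}\,,
$$
where $\dim(\lambda/1^j)$ counts standard tableaux of the skew shape. By \cite[Theorem 8.1]{OO} this number is the shifted elementary symmetric function $e_j^*(\lambda)$, which is the coefficient of $w^j$ in (\ref{Z}).

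The function $e_j^*$ is a symmetric polynomial in the numbers $\lambda_i-i$, $i=1,\dots,\nu$, and its top degree part is the elementary symmetric polynomial \cite{OO}. Hence $Z_\lambda$ determines $\lambda$.

The group $S_I$ commutes with $Q$ and so preserves $V_{m,c}$. The only eigenvalue of (\ref{central}) on $V_{m,c}$ is the limit (\ref{type}). Thus exactly one $S^\lambda$ occurs in $V_{m,c}$. $\blacksquare$

\pf{Proof of Theorem \ref{t2}(c)} Let $u^0$ be imaginary. Since $\tau$ is imaginary, (\ref{kernel}) gives
\begin{equation}\label{adj}
Q(s,z)^\dagger=(-1)^nQ(-\bar s,-\bar z)\,.
\end{equation}
So the commuting operators $Q(s,z)$ are normal, and they act on $V_{m,c}$ as scalars.

Put $\Psi=\mathcal D_c\psi$. By (\ref{adj}) and (\ref{q}), $\overline{\Psi(s,z)}=(-1)^n\Psi(-\bar s,-\bar z)$. We have $-\overline{z_l^\pm}\equiv z_l^\pm$ modulo $\Lambda_n$. So for imaginary $s$ both values $\Psi(s,z_l^\pm)$ lie in $\imath^n\mR$, and $c$ is real by (\ref{recover}).

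Put $G=G_{u^0}$. By part (b), $V_{m,c}$ is a sum of copies of one irreducible $G$-module. It remains to show that there is only one copy. We do this in three steps.

{\em Step 1: functions on $\cX$ act by holomorphic matrices.} Let $\cO$ be the ring of germs at $u^0$ of holomorphic functions on the hyperplane, and let $\gm$ be its maximal ideal. The group $G$ acts as a reflection group. So $\cO$ is free over $\cO^G$, and $\cO^G$ is the local ring of $\mP$ at $D$. The algebra
$$
\mathcal A=\bigoplus_{c\in\varpi^{-1}(D)}\cO_{\cX,c}
$$
is finite over $\cO^G$, and its summands have ranks $\mu_c$. For $g\in\mathcal A$ and generic $u$ near $u^0$, let $\hat g(u)$ be the operator on $V_m$ that multiplies each basis vector $v_{c'}$ of Lemma \ref{l7} by $g(c')$.

Choose a general point $s_*$. By (\ref{recover}), the functions $c\mapsto q_{m,c}(s_*,z_l^\pm)$ separate the points of the fibre and contain local coordinates at each of them. They therefore generate the quotient of $\mathcal A$ by the maximal ideal of $\cO^G$. By Nakayama's lemma they generate $\mathcal A$ as an $\cO^G$-algebra.

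It follows that every $\hat g$ is a polynomial in the operators $Q(s_*,z_l^\pm)$ with coefficients in $\cO^G$. In particular $\hat g$ is holomorphic at $u^0$, and $\hat g(u^0)$ acts on $V_{m,c}$ as a scalar.

{\em Step 2: a cyclic module.} By Step 1, $\cF=V_m\otimes\cO$ is an $\mathcal A$-module. The group $G$ acts on $\cF$ by permuting the colours and the variables $u_i$ simultaneously. This action commutes with $Q$, and hence with $\mathcal A$.

The idempotent of $\mathcal A$ at $c$ cuts out a direct summand $\cF_c$. It is a free $\cO$-module of rank $\mu_c$, with $\cF_c/\gm\cF_c=V_{m,c}$. The invariants $\mathcal M=\cF_c^{\,G}$ form a direct summand of a free $\cO^G$-module, so $\mathcal M$ is free over $\cO^G$. Its rank is $\mu_c$, by Galois descent for the fields of fractions.

A regular system of parameters of $\cO^G$ is a regular sequence on $\mathcal M$. Thus $\mathcal M$ has maximal depth over the regular local ring $\cO_{\cX,c}$, and it is free over that ring by the Auslander-Buchsbaum formula. Comparing ranks over $\cO^G$ gives $\mathcal M\cong\cO_{\cX,c}$. So $\mathcal M$ is a cyclic $\mathcal A$-module.

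{\em Step 3: the leading term.} We have $\gm^d\cF_c/\gm^{d+1}\cF_c=V_{m,c}\otimes\gm^d/\gm^{d+1}$. Since $\mathcal M\ne0$, there is a least $d$ such that
$$
K=\big(V_{m,c}\otimes\gm^d/\gm^{d+1}\big)^G\ne0\,.
$$
Taking invariants is exact, so $\mathcal M\subset\gm^d\cF_c$ and $\mathcal M$ maps onto $K$. Thus $K$ is a cyclic $\mathcal A$-module. An element $g\in\mathcal A$ acts on $K$ through $\hat g(u^0)$, that is, as a scalar. Hence $\dim K=1$. But $\dim K$ is divisible by the number of copies of the irreducible module in $V_{m,c}$. This number is therefore one. $\blacksquare$

\pf{Proof of Theorem \ref{t3}} At $u=0$ we have $s_m=-m\tau/n$, and (\ref{bethe}) is the stated condition. The transfer matrix lies in the group algebra of permutations of sites, and $G_u=S_n$ permutes the colours. Under these two groups,
$$
V=\bigoplus_\lambda S^\lambda\otimes S^\lambda\,.
$$
By Theorem \ref{t2}, each pair $(m,c)$ has real $c$, and its eigenspace is a single copy of the colour module $S^\lambda$, where $\lambda$ is its type.

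So the $Q(s,z)$ are diagonalizable on the site module $S^\lambda$, with simple joint spectrum labelled by the pairs of type $\lambda$. There are $\dim S^\lambda$ such pairs. Different modules have no eigenvalue in common. Hence the $Q(s,z)$ generate the algebra of all diagonal matrices in $\mC[S_n]=\bigoplus_\lambda{\rm End}\,S^\lambda$, which is maximal commutative.

Schur-Weyl duality gives the decomposition of $(\mC^N)^{\otimes n}$. Finally, $\sum_{a<b}P_{ab}$ acts on $S^\lambda$ by $\sum_{(i,j)\in\lambda}(j-i)$. So (\ref{energy}) follows from (\ref{T0}) and (\ref{Teig}). $\blacksquare$

\section{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}

\subsection{Elliptic functions}

Let $\vth(z)=\vth(z|\,\tau)$ be the odd theta function with simple zeros on $\Lambda$. Put
\begin{equation}\label{A1}
\phi(u,z)=\frac{\vth'(0)\vth(u+z)}{\vth(u)\vth(z)}\,,\qquad E_1(z)=\frac{\vth'(z)}{\vth(z)}\,,\qquad \wp(z)=\kappa-E_1'(z)\,,\qquad\kappa=\frac{\vth'''(0)}{3\vth'(0)}\,.
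\end{equation}
Then $\phi(u,z)=\phi(z,u)=-\phi(-u,-z)$. Both $\phi$ and $E_1$ have period $1$, and
\begin{equation}\label{A2}
\begin{gathered}
\phi(u,z+\tau)=e^{-2\pi\imath u}\phi(u,z)\,,\qquad E_1(z+\tau)=E_1(z)-2\pi\imath\,,\\
\phi'(u,z)=\phi(u,z)\big(E_1(u+z)-E_1(z)\big)\,,\qquad
\log\big(z\,\phi(u,z)\big)=zE_1(u)-\tfrac12z^2\wp(u)+O(z^3)\,.
\end{gathered}
\end{equation}
We use the Fay identity and its degeneration:
\begin{gather}
\phi(\hbar,z)\phi(\eta,w)=\phi(\hbar-\eta,z)\phi(\eta,z+w)+\phi(\eta-\hbar,w)\phi(\hbar,z+w)\,,\label{A3}\\
\phi(\eta,z)\phi(\eta,w)=\phi(\eta,z+w)\big(E_1(\eta)+E_1(z)+E_1(w)-E_1(z+w+\eta)\big)\,.\label{A4}
\end{gather}
It follows from (\ref{A4}) that
\begin{equation}\label{A5}
\phi(v,x)\phi(w,-x)=\phi'(v-w,x)-\phi(v-w,x)\big(E_1(v)-E_1(w)\big)\,.
\end{equation}
For $v=w$ the right side becomes $E_1'(x)-E_1'(v)=\wp(v)-\wp(x)$. Finally,
\begin{equation}\label{A6}
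k(z)=\sum_{a=0}^{n-1}E_1(z+a/n)\,,\qquad \sum_{a=1}^{n-1}E_1(a/n)=0\,.
\end{equation}
In the first formula the difference of the two sides is entire, elliptic and odd, hence zero. The second follows from $E_1(1-z)=-E_1(z)$.

\subsection{Proof of the energy formula (\ref{Teig})}

Take $s_m=0$ and put $r=n-1$. By (\ref{A6}),
$$
k(z)=\frac1z+\kappa_nz+O(z^3)\,,\qquad \kappa_n=n\kappa-\sum_{a=1}^{n-1}\wp(a/n)\,,\qquad \wp_n=\kappa_n-k'\,.
$$
As in (\ref{A2}), $\log(z\Phi(s,z))=zk(s)-\frac12z^2\wp_n(s)+O(z^3)$. Expanding the determinant in $\mathcal D_c$ gives $a_1=-W'/W$ and
$$
2Wa_2=W''-\sum_l\Wr(f_1,\dots,f_l'',\dots,f_r)=W''-2r\,\wp_nW-\dot W\,,
$$
with $a_2=0$ when $r=1$. The last equality uses the Lam\'e equation $f_l''=2\wp_nf_l+\dot f_l$. By (\ref{qexp}),
$$
z^nq_{m,c}=e^{2\pi\imath mz}\,(zk(z))^r\,z\Phi(s,z)\,\Big(1-a_1z+\big(a_2-rk'(s)\big)z^2+O(z^3)\Big)\,.
$$
So the coefficient of $z^2$ in $\log(z^nq_{m,c})$ is
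$$
r\wp_n-\tfrac12\wp_n+a_2-\tfrac12a_1^2=\tfrac12\Big((\log W)''-\wp_n-\dot W/W\Big)\,.
$$
The Bethe equations give $(\log W)''=\sum_iE_1'(s-u_i)-k'(s)$. The coefficient therefore equals
$$
\tfrac12\Big(-\sum_i\wp(s-u_i)+\sum_{a=1}^{n-1}\wp(a/n)-\dot W/W\Big)\,.
$$
By (\ref{QT}) and (\ref{A2}), the same coefficient is $-\frac12\sum_i\wp(s-u_i)$ minus the eigenvalue of $T(s)$. Comparing the two expressions gives (\ref{Teig}). $\blacksquare$

\end{document}
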